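\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\OR}{\Omega_{\mathbb{R}}}
\newcommand{\tOR}{\widetilde{\Omega}_{\mathbb{R}}}
\newcommand{\sH}{\mathsf{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spherical $CR$ manifolds of dimension three]{Uniformization of spherical $CR$ manifolds of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed spherical $CR$ $3$-manifold, not assumed to be embeddable. We prove that if the $CR$ Yamabe invariant of $M$ is positive, then the developing map $\Phi:\tM\to S^3$ is injective. As consequences, $M$ is uniformizable and embeddable, it is a connected sum of spherical space forms and copies of $S^1\times S^2$, and its $CR$ mass is positive unless it is the standard sphere. If the invariant is zero, injectivity fails exactly when $\tM$ is the universal covering of the complement of an $\R$-circle. The proof is a mountain pass argument for a function of two points, and it applies in every dimension.
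\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A $CR$ manifold of dimension $2n+1$ is spherical if it is locally equivalent to the boundary $S^{2n+1}$ of the unit ball $B\subset\C^{n+1}$. Throughout the paper $M$ is closed, connected and spherical. Its universal covering $\tM$ carries a developing map
\[
\Phi:\tM\to S^{2n+1}.
\]
This is a $CR$ immersion, equivariant under the holonomy homomorphism $\Phi_*:\pi_1(M)\to PU(n+1,1)$. If $\Phi$ is injective, then $M$ is uniformizable, that is, a quotient of a domain in the sphere by a group of $CR$ automorphisms.

Schoen and Yau \cite{SY} showed that the developing map of a closed conformally flat manifold of positive scalar curvature is injective. Cheng, Chiu and Yang \cite{CCY}, following unpublished work of Z.~Li, proved a $CR$ version: if the $CR$ Yamabe invariant $\lambda(M)$ is positive, then $\Phi$ is injective for $n\geq3$, and also for $n=2$ under an integrability condition $s(M)<1$ on the minimal Green's function $G$ of $\tM$. Their proof needs the nonnegativity of the $CR$ Paneitz operator and the integrability of $G^{2-2/n}$ at infinity. Neither is available for $n=1$.

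Dimension three is different for geometric reasons too. Rossi spheres close to the standard sphere have $\lambda>0$, but they do not embed in any $\C^N$, their mass is negative, and their Yamabe quotient has no minimizer \cite{CMY2}. Accordingly, the positive mass theorem of Cheng, Malchiodi and Yang \cite{CMY1} assumes that the Paneitz operator is nonnegative. For $\lambda>0$ this is equivalent to embeddability (\cite{ChCY}, \cite{Ta}). See \cite{Ch} for a recent survey.

We solve the uniformization problem for $\lambda(M)\ge0$ in dimension three with no such assumption. There is one family of exceptions. Let
\[
\OR:=S^3\setminus(S^3\cap\R^2)
\]
be the complement of an $\R$-circle, one of the homogeneous spherical $CR$ manifolds in \cite{BS}. Its fundamental group is $\mathbb Z$. We denote its universal covering by $\tOR$.

\begin{thmA}
Let $M$ be a closed spherical $CR$ manifold of dimension $2n+1\geq3$.

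(a) If $\lambda(M)>0$, then $\Phi$ is injective.

(b) If $\lambda(M)=0$, then $\Phi$ is injective unless $n=1$ and $\tM$ is $CR$ equivalent to $\tOR$.
\end{thmA}

Some closed quotients of $\tOR$ are not uniformizable (Remark \ref{sharp}), so positivity cannot be weakened in (a).

Theorem A leads to a classification. For a discrete group $\Gamma\subset PU(2,1)$, let $\Omega(\Gamma)\subset S^3$ be its domain of discontinuity and $\delta(\Gamma)$ its critical exponent (see Section 5). We orient a $CR$ $3$-manifold by $\theta\wedge d\theta$, where $\theta$ is a contact form.

\begin{thmB}
A closed spherical $CR$ $3$-manifold $M$ has $\lambda(M)\geq0$ if and only if it is $CR$ equivalent to one of the following:
\begin{enumerate}
\item[(i)] $\Omega(\Gamma)/\Gamma$, where $\Gamma$ is convex cocompact, $\delta(\Gamma)\leq1$, $\Omega(\Gamma)$ is simply connected, and $\Gamma$ acts freely on it;
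\item[(ii)] a quotient of the Heisenberg group by a group preserving its standard contact form;
\item[(iii)] a quotient of $\tOR$.
\end{enumerate}
We have $\lambda(M)>0$ exactly in case (i) with $\delta(\Gamma)<1$. In case (i), $M$ is embeddable and is diffeomorphic, as an oriented manifold, to
\begin{equation}\label{sum}
S^3/F_1\,\#\cdots\#\,S^3/F_k\,\#\,m(S^1\times S^2),
\end{equation}
where the $F_j\subset U(2)$ are finite groups acting freely on $S^3$. Conversely, each oriented manifold \eqref{sum} carries a spherical $CR$ structure with $\lambda>0$.
\end{thmB}

In cases (ii) and (iii) a finite cover of $M$ is a circle bundle. So, for instance, every spherical $CR$ structure on a closed hyperbolic $3$-manifold has $\lambda<0$. Since embeddability is now a conclusion, the behavior of the Rossi spheres cannot occur among spherical structures.

\begin{corC}
Let $M$ be a closed spherical $CR$ $3$-manifold with $\lambda(M)>0$, other than the standard sphere. Then its $CR$ Paneitz operator is nonnegative, its $CR$ mass is positive at every point, and $\lambda(M)<\lambda(S^3)$. The set of its contact forms with Tanaka-Webster curvature $1$ is compact. Moreover, the $CR$ Yamabe quotient has a minimizer on every closed spherical $CR$ $3$-manifold.
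\end{corC}

Our proof of Theorem A uses neither a Bochner formula nor the minimal Green's function. We write the lift of a contact form of $M$ as $e^{\varphi}\Phi^*\theta_0$, where $\theta_0$ is the standard form of the sphere, and study
\[
E(x,y)=e^{\varphi(x)+\varphi(y)}\,\big|1-\Phi(x)\cdot\overline{\Phi(y)}\big|^2
\]
on $\tM\times\tM$. Up to a constant, $E^{-n/2}$ is the pulled back Green's function of the sphere used in \cite{CCY}, but here both points move. If $\Phi$ is not injective, $E$ has zeros off the diagonal, and a mountain pass separates them from the diagonal. In Section 3 this yields, in a limit, a critical point of Morse index at most one. In Section 4 we show that positive curvature forces index at least two. The equality case of this estimate leads to $\tOR$.

The index bound at a mountain pass is a classical principle (\cite{Ho}, \cite{FG}), and we prove the noncompact version that we need. Moving two points in directions related by a reflection is a device from two-point maximum principles such as \cite{AC} and \cite{Br}. For quotients by convex cocompact groups, the relation between $\delta(\Gamma)$ and the sign of $\lambda$ is due to Nayatani \cite{Na} and Wang \cite{Wa}. Our passage from injectivity to convex cocompactness parallels the conformal results of \cite{SY} and Izeki \cite{Iz}.

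\begin{rem}
For $n=2$, Theorem A removes the condition $s(M)<1$ from \cite{CCY}. The proof of positivity of the mass in \cite[Section 5]{CCY}, due to Z.~Li, requires only the injectivity of $\Phi$. It therefore applies in dimension five without that condition and without the spin assumption of \cite{CC2}.
\end{rem}

\section{Transformation laws and a two-point function}

We use the pseudohermitian calculus of \cite{Lee1} and \cite{Lee2}. All contact forms have positive Levi form. We write $R$ for the Tanaka-Webster scalar curvature, $A$ for the torsion, and $\Delta_bf=-(f_\alpha{}^\alpha+f_{\bar\alpha}{}^{\bar\alpha})$ for the sublaplacian. Put $D_\theta=(2+\frac2n)\Delta_b+R$. If $\hat\theta=u^{2/n}\theta$, then
\begin{equation}\label{TL}
D_\theta(uf)=u^{1+\frac2n}D_{\hat\theta}f,\qquad \hat R=u^{-1-\frac2n}D_\theta u .
\end{equation}
The invariant $\lambda(M)$ is the infimum of $\int_MR\,\theta\wedge(d\theta)^n$ over contact forms of volume one. It is positive if and only if some contact form has $R>0$, and zero if and only if some contact form has $R\equiv0$; one takes for $u$ the first eigenfunction of $D_\theta$ (see \cite{JL}).

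On the Heisenberg group $H^n=\C^n\times\R$ we set
\[
\Theta=dt+i\sum_\alpha(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha),\quad Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t,\quad w=t+i|z|^2 .
\]
By \eqref{TL}, the curvature of $e^\varphi\Theta$ is
\begin{equation}\label{R}
R=-\frac{n+1}{2}e^{-\varphi}\sum_\alpha\big(Z_\alpha\bar Z_\alpha\varphi+\bar Z_\alpha Z_\alpha\varphi+n|Z_\alpha\varphi|^2\big).
\end{equation}

\begin{lem}\label{jets}
Let $\theta=e^\varphi\Theta$ near $0\in H^n$, with $d\varphi(0)=0$. Let $\sH$ be the real Hessian of $\varphi(\cdot,0)$ at $0\in\R^{2n}$. Then
\[
R(0)=-\tfrac{n+1}{4}e^{-\varphi(0)}\tr\sH .
\]
If $n=1$ and $R\equiv0$, then in the frame $Z=Z_1$,
\[
A_{11}(0)=i\,\partial_z^2\varphi(0),\qquad A_{11,\bar1}(0)=-3\,\partial_z\partial_t\varphi(0).
\]
\end{lem}

\begin{proof}
The first formula is \eqref{R} at the origin. Let $n=1$. By the transformation laws in \cite{Lee1}, we have $A_{11}=i(ZZ\varphi-(Z\varphi)^2)$, and the restriction of the connection form to the contact plane is linear in $Z\varphi,\bar Z\varphi$. This gives the formula for $A_{11}(0)$, and also $A_{11,\bar1}(0)=i\bar ZZZ\varphi(0)$. Now apply $Z$ to the equation $R=0$ and use $[Z,\bar Z]=-2i\partial_t$. At the origin we get
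\[
0=Z(Z\bar Z+\bar ZZ)\varphi=2\bar ZZZ\varphi-6i\,\partial_z\partial_t\varphi . \qedhere
\]
\end{proof}

Equip $\C^{n+2}$ with the hermitian form
\[
\langle V,W\rangle=V_1\bar W_1+\dots+V_{n+1}\bar W_{n+1}-V_{n+2}\bar W_{n+2},
\]
and identify $\xi\in S^{2n+1}$ with the null line through $(\xi,1)$. Let $X$ be a lift, by nonzero null vectors, of a map into the sphere. The $1$-form $-i\langle dX,X\rangle$ is real. It is unchanged by $U(n+1,1)$, and it is multiplied by $|\mu|^2$ when $X$ is multiplied by a function $\mu$. For $X=(\xi,1)$ it is the standard contact form $\theta_0$.

Let $\theta$ be a contact form on $M$, and use the same letter for its lift to $\tM$. Write $\theta=e^\varphi\Phi^*\theta_0$ and put $X=e^{\varphi/2}(\Phi,1)$. Up to a factor of modulus one, $X$ is the only lift of $\Phi$ with $-i\langle dX,X\rangle=\theta$. For $g\in U(n+1,1)$ we define
\begin{equation}\label{E}
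E_g(x,y):=|\langle X(x),gX(y)\rangle|^2,\qquad E:=E_{\mathrm{id}} .
\end{equation}
These are smooth functions on $\tM\times\tM$, and $E_g(x,y)=E_{g^{-1}}(y,x)$. The function $E$ vanishes exactly where $\Phi(x)=\Phi(y)$. Replacing $\theta$ by $e^h\theta$ multiplies $E_g$ by $e^{h(x)+h(y)}$.

For $\gamma\in\pi_1(M)$, let $\hat\gamma\in U(n+1,1)$ represent $\Phi_*(\gamma)$. Since $\gamma^*\theta=\theta$, the lifts $X\circ\gamma$ and $\hat\gamma X$ differ by a factor of modulus one. Hence
\begin{equation}\label{equiv}
E(\gamma_1x,\gamma_2y)=E_{\hat\gamma_1^{-1}\hat\gamma_2}(x,y).
\end{equation}

We close this section with the exceptional model.

\begin{lem}\label{model}
The group $SO_0(2,1)$ acts simply transitively on $\OR$. Every closed quotient of $\tOR$ by a group of $CR$ automorphisms has $\lambda=0$, and its developing map is not injective.
\end{lem}

\begin{proof}
Let $q(V)=V_1^2+V_2^2-V_3^2$. A null vector $V$ has $q(V)=0$ if and only if $\re V$ and $\im V$ are orthogonal null vectors of $\R^{2,1}$, that is, if and only if $V$ is a multiple of a real vector. So each point of $\OR$ has a lift with $q(V)=2$, unique up to sign. The equations $\langle V,V\rangle=0$, $q(V)=2$ say that $\im V$ is a unit timelike vector and $\re V$ is a unit vector orthogonal to it. Thus $\OR$ is the unit tangent bundle of the hyperbolic plane, which proves the first claim.

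The form $\theta_\R=\theta_0/|q(\xi,1)|$ is invariant under $PO(2,1)$, which is the stabilizer of the $\R$-circle \cite{Gol}. In Heisenberg coordinates in which the circle is the line $\{\im z=t=0\}$, the form $\theta_\R$ is a constant multiple of $e^\varphi\Theta$, where $\varphi=-\log|q_0|$ and $q_0=w-iz^2$. Put $s=\im z$. Then $\bar Zq_0=0$, $Zq_0=4s$ and $\im q_0=2s^2$. Therefore
\[
Z\varphi=-\frac{2s}{q_0},\qquad \bar ZZ\varphi=-\frac{i}{q_0},\qquad 2\re\bar ZZ\varphi=-\frac{4s^2}{|q_0|^2}=-|Z\varphi|^2,
\]
and $R\equiv0$ by \eqref{R}. A $CR$ automorphism of $\tOR$ covers an element of $PU(2,1)$ preserving $\OR$. So $\theta_\R$ descends to every quotient of $\tOR$. The developing map of such a quotient is the infinite cyclic covering $\tOR\to\OR$.
\end{proof}

\begin{rem}\label{sharp}
Let $\Gamma_0\subset SO_0(2,1)$ be the group of a closed hyperbolic surface. Then $M_0=\OR/\Gamma_0$ is a circle bundle with nonzero even Euler number, so it has a fiberwise double cover $M_1$. The developing image of $M_1$ is $\OR$ and its holonomy group is $\Gamma_0$. If $M_1$ were uniformizable it would thus be equivalent to $M_0$, whose Euler number is twice as large. So $M_1$ has $\lambda=0$ and is not uniformizable.
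\end{rem}

\section{A mountain pass on the universal covering}

No curvature assumption is made in this section. We lift a Riemannian metric from $M$ to $\tM$ and give $\tM\times\tM$ the product metric. We fix a compact set $K\subset\tM$ whose translates by $\pi_1(M)$ cover $\tM$. The \emph{index} of a critical point is the number of strictly negative eigenvalues of the Hessian.

The function $E$ need not satisfy the Palais-Smale condition. The next lemma is our substitute, and it is the reason for introducing the family $E_g$.

\begin{lem}\label{compact}
For each $C>1$, the set of $(g,x,y)\in U(n+1,1)\times K\times K$ with
\[
C^{-1}\leq E_g(x,y)\leq C,\qquad |dE_g|(x,y)\leq C
\]
is compact.
\end{lem}

\begin{proof}
The set is closed, so it suffices to bound $g$. Write $gX(y)=\mu(\zeta,1)$ with $\zeta\in S^{2n+1}$, and let $k(\xi)=1-\xi\cdot\bar\zeta$. Then
\[
E_g(\cdot,y)=e^{\varphi}|\mu|^2|k\circ\Phi|^2 .
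\]
The Euclidean gradient of $\log|k|$ has length $1/|k|$, and on the sphere its radial component is $1-\re(1/k)$. So its tangential part has squared length
\[
(\im(1/k))^2+2\re(1/k)-1 .
\]
Since $\re k\geq0$, this tends to infinity as $k\to0$. By hypothesis $d\log E_g$ is bounded at $(x,y)$, and $\varphi$, $d\varphi$, $(d\Phi)^{-1}$ are bounded on $K$. Thus $|k(\Phi(x))|$ is bounded below. It follows that $\mu$, and hence $gX(y)$, is bounded. Exchanging the two points shows that $g^{-1}X(x)$ is bounded.

Now put $V=X(x)-\langle X(x),gX(y)\rangle\, gX(y)$. Both $V$ and $g^{-1}V$ are bounded, and $\langle V,V\rangle=-2E_g(x,y)\leq-2/C$. Since $U(n+1,1)$ acts properly on $\{\langle V,V\rangle=-1\}$, the element $g$ is bounded.
\end{proof}

\begin{lem}\label{MP}
Let $f$ be a smooth function on a complete connected Riemannian manifold $N$ of dimension at least two, and let $p_0,p_1\in N$. Let $c$ be the infimum of $\max_\sigma f$ over paths $\sigma$ from $p_0$ to $p_1$, and put
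\[
W_\eta=\{|f-c|<\eta,\ |df|<\eta\}.
\]
Assume that $c>\max(f(p_0),f(p_1))$, and that for some $\eta_0,C>0$ we have $|\nabla^2f|+|\nabla^3f|\leq C$ within distance $1$ of $W_{\eta_0}$. Then for each $\eta>0$ there is a point of $W_\eta$ at which $\Hess f$ has at most one eigenvalue $\leq-\eta$, counted with multiplicity.
\end{lem}

\begin{proof}
Otherwise there is $\kappa\in(0,\eta_0]$ such that $\Hess f$ has at least two eigenvalues $\leq-\kappa$ at every point of $W_\kappa$. Let $D=\{f<c\}$. By the definition of $c$, the points $p_0$ and $p_1$ lie in different components of $D$.

\medskip
\textbf{Step 1: For small $\eta$, no path in $D\cup W_\eta$ joins $p_0$ to $p_1$.} For $p\in W_\kappa$ let
\[
V_p=\{v\in T_pN:\ |v|=1,\ \Hess f(v,v)<-\kappa/2\}.
\]
This set deformation retracts onto the unit sphere of the sum of the eigenspaces with eigenvalue $<-\kappa/2$. That sum has dimension at least two, so $V_p$ is nonempty and connected. Put $r=\min(1,\kappa/C)$. For $v\in V_p$ and $0\leq s\leq r$, Taylor's formula gives
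\begin{equation}\label{taylor}
f(\exp_psv)\leq f(p)+s\,df(v)-\kappa s^2/12 .
\end{equation}
Fix $\eta>0$ with $2\eta<\kappa r^2/12$. For $p\in W_\eta$, the connected set $\exp_p(rV_p)$ lies in $D$ by \eqref{taylor}. Let $\ell(p)$ be the component of $D$ that contains it. The function $\ell$ is locally constant on $W_\eta$, because $D$ is open and the inequality defining $V_p$ is strict.

Suppose $p\in W_\eta\cap D$. Since $V_p=-V_p$, we can choose $v\in V_p$ with $df(v)\leq0$. Then \eqref{taylor} shows that $p\in\ell(p)$. Hence $\ell$ extends to a locally constant function on the open set $D\cup W_\eta$ that assigns to each point of $D$ its own component. This proves Step 1.

\medskip
\textbf{Step 2: Such a path exists.} Take a path $\sigma$ from $p_0$ to $p_1$ with $\max_\sigma f<c+\varepsilon$. Let $F_t$ be the flow of the bounded vector field $Y=-(1+|\nabla f|^2)^{-1/2}\nabla f$. Note that $df(Y)\leq-|Y|^2$.

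Suppose that $p\in\sigma$ and $F_1(p)\notin D$. Then $c\leq f(F_t(p))<c+\varepsilon$ for $0\leq t\leq1$, and $\int_0^1|Y|^2(F_t(p))\,dt<\varepsilon$. So this trajectory has length less than $\sqrt\varepsilon$. For small $\varepsilon$ it contains a point with $|df|<\sqrt{2\varepsilon}$, and that point lies in $W_{\eta_0}$. The bound on $\nabla^2f$ now gives $|df|(F_1(p))\leq(\sqrt2+C)\sqrt\varepsilon$.

Thus $F_1(\sigma)\subset D\cup W_\eta$ if $\varepsilon$ is small. Adding the trajectories of $p_0$ and $p_1$, which lie in $D$, we contradict Step 1.
\end{proof}

Suppose now that $\Phi$ is not injective. Fix $x_0\neq x_1$ in $\tM$ with $\Phi(x_0)=\Phi(x_1)$. For a contact form $\theta$ on $M$ we set
\[
c(\theta):=\inf_\sigma\max_\sigma E,
\]
where $\sigma$ runs over the paths in $\tM\times\tM$ from $(x_0,x_0)$ to $(x_0,x_1)$.

\begin{prop}\label{saddle}
We have $0<c(\theta)<\infty$. There exist $g\in U(n+1,1)$ and a critical point $(x,y)\in K\times K$ of $E_g$, of index at most one, with $E_g(x,y)=c(\theta)$.
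\end{prop}

\begin{proof}
By equivariance and the compactness of $M$, there is $r>0$ such that $\Phi$ is injective on every closed ball of radius $r$. So $E>0$ on the set of pairs at distance exactly $r$. This set is compact modulo the diagonal action of $\pi_1(M)$, which preserves $E$. Hence $E$ has a positive lower bound on it. Every path $\sigma$ meets this set, so $c:=c(\theta)>0$. Clearly $c<\infty$, and $E$ vanishes at both endpoints.

We apply Lemma \ref{MP} with $f=E$ and $\eta_0=c/2$. Write a point of $W_{\eta_0}$ as $(\gamma_1x,\gamma_2y)$ with $x,y\in K$. By \eqref{equiv}, the isometry $\gamma_1\times\gamma_2$ pulls $E$ back to some $E_g$. By Lemma \ref{compact}, $(g,x,y)$ lies in a fixed compact set. This gives the required bounds on the derivatives of $E$.

Lemma \ref{MP} now provides triples $(g_j,x_j,y_j)$ in this compact set such that, at $(x_j,y_j)$, we have $E_{g_j}\to c$ and $|dE_{g_j}|\to0$, and $\Hess E_{g_j}$ has at most one eigenvalue $\leq-1/j$. The limit of a convergent subsequence has the stated properties.
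\end{proof}

\section{The index estimate and injectivity of the developing map}

The curvature enters only through the following pointwise statement.

\begin{prop}\label{index}
Let $(x,y)$ be a critical point of $E_g$ of index at most one, with $E_g(x,y)>0$. Suppose that $R(x)\geq0$ and $R(y)\geq0$.

(a) Then $n=1$ and $R(x)=R(y)=0$.

(b) If $R\equiv0$, then $A_{11}\neq0$ and $A_{11,\bar1}=0$ at both $x$ and $y$.
\end{prop}

\begin{proof}
\textbf{Step 1: The Hessian.} The null vectors $X(x)$ and $gX(y)$ are not orthogonal. So there are linear coordinates $V=(V_0,V',V_\infty)\in\C\times\C^n\times\C$ in which
\[
\langle V,W\rangle=2V'\cdot\overline{W'}+iV_\infty\bar W_0-iV_0\bar W_\infty
\]
and in which these two vectors are multiples of $(1,0,0)$ and $(0,0,1)$. Define Heisenberg coordinates $(z,t)$ centered at $x$ and $(z',t')$ centered at $y$ by requiring that
\begin{align*}
X&\ \text{ be proportional to }\ (1,z,w)&&\text{near }x,\\
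gX&\ \text{ be proportional to }\ (-w',iz',1)&&\text{near }y .
\end{align*}
Here $w=t+i|z|^2$ and $w'=t'+i|z'|^2$. The contact form associated with each of the two lifts on the right is $\Theta$, in the respective coordinates. Their hermitian product is $-i(1+2z\cdot\bar z'+w\bar w')$. Write $\theta=e^{\varphi}\Theta$ near $x$ and $\theta=e^{\psi}\Theta$ near $y$, with $\varphi$ now denoting the factor relative to $\Theta$. Then
\begin{align}
\log E_g&=\varphi(z,t)+\psi(z',t')+\log|1+2z\cdot\bar z'+w\bar w'|^2\notag\\
&=\varphi(z,t)+\psi(z',t')+4\re(z\cdot\bar z')+2tt'+O_3,\label{expand}
\end{align}
where $O_3$ vanishes to third order in the Euclidean sense. In particular $d\varphi(0)=d\psi(0)=0$.

Let $Q$ be the Hessian of $\log E_g$ at $(x,y)$. It has the same index as $\Hess E_g$. From now on we regard $z,z'$ as column vectors in $\R^{2n}$. On the horizontal subspace $\{t=t'=0\}$, the quadratic form $Q$ equals
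\begin{equation}\label{Q}
z^T\sH z+z'^T\sH'z'+8z^Tz',
\end{equation}
where $\sH$ and $\sH'$ are the horizontal Hessians of $\varphi$ and $\psi$. By Lemma \ref{jets}, $\tr\sH\leq0$ and $\tr\sH'\leq0$.

\medskip
\textbf{Step 2: Reflection.} The form \eqref{Q} is nonzero and has nonpositive trace. So $Q(e,e)<0$ for some horizontal vector $e$. As the index is at most one, $Q$ is nonnegative on the $Q$-orthogonal complement $e^\perp$ of $e$ in the full tangent space. The horizontal vectors in $e^\perp$ are given by an equation
\[
a^Tz+b^Tz'=0,\qquad a,b\in\R^{2n}.
\]

We claim that $a\neq0$. If $a=0$, then $\sH\geq0$, and so $\sH=0$. Choose $z'\neq0$ with $b^Tz'=0$ and take $z=-sz'$. For large $s$ this vector of $e^\perp$ makes \eqref{Q} negative, a contradiction. In the same way $b\neq0$.

Let $O$ be a reflection in a hyperplane of $\R^{2n}$ that takes $a/|a|$ to $b/|b|$. Then $\tr O=2n-2$. For every $\zeta\in\R^{2n}$, the horizontal vector
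\[
v(\zeta)=(z,z')=(|b|\zeta,\,-|a|O\zeta)
\]
lies in $e^\perp$. Hence the quadratic form $\zeta\mapsto Q(v(\zeta),v(\zeta))$ is nonnegative. Taking its trace, we obtain
\begin{equation}\label{trace}
0\leq|b|^2\tr\sH+|a|^2\tr\sH'-16(n-1)|a||b| .
\end{equation}
No term on the right is positive. So $n=1$ and $\tr\sH=\tr\sH'=0$, which proves (a).

\medskip
\textbf{Step 3: The equality case.} Since equality holds in \eqref{trace}, we have $Q(v(\zeta),v(\zeta))=0$ for all $\zeta$. As $Q\geq0$ on $e^\perp$, the vector $v(\zeta)$ is $Q$-orthogonal to all of $e^\perp$. It is also $Q$-orthogonal to $e$. So it lies in the kernel of the full Hessian $Q$.

Pairing $v(\zeta)$ with the horizontal vectors $(z,0)$ gives $|b|\sH=4|a|O$. Thus $\sH$ is trace free and nonzero, that is, $\partial_z^2\varphi(0)\neq0$. Next pair $v(\zeta)$ with $\partial_t$. The quadratic part of \eqref{expand} has no term involving both $t$ and $z'$, so we get $\partial_z\partial_t\varphi(0)=0$. Lemma \ref{jets} now gives (b) at $x$. It holds at $y$ because $E_g(x,y)=E_{g^{-1}}(y,x)$.
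\end{proof}

\begin{proof}[Proof of Theorem A]
Choose $\theta$ with $R>0$ if $\lambda(M)>0$, and with $R\equiv0$ if $\lambda(M)=0$. Suppose that $\Phi$ is not injective. By Propositions \ref{saddle} and \ref{index}, we must have $n=1$ and $R\equiv0$, and the torsion is nonzero somewhere. This proves (a), and (b) for $n\geq2$. It remains to identify $\tM$.

\medskip
\textbf{Step 1: $A_{11,\bar1}\equiv0$.} Let $\Sigma\subset M$ be the closed set where $A_{11,\bar1}=0$, and suppose that $\Sigma\neq M$. Choose $\chi\in C^\infty(M)$ with $\chi>0$ on $\Sigma$ and $\int_M\chi\,\theta\wedge d\theta=0$. By subellipticity, $\Delta_bh=\chi$ has a smooth solution. For small $\varepsilon>0$, the contact form $\theta_\varepsilon=(1+\varepsilon h)^2\theta$ has curvature
\[
R_\varepsilon=4\varepsilon(1+\varepsilon h)^{-3}\chi ,
\]
and its two-point functions are
\[
E^\varepsilon_g(x,y)=(1+\varepsilon h(x))^2(1+\varepsilon h(y))^2E_g(x,y).
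\]
In particular $c(\theta_\varepsilon)\to c(\theta)>0$ as $\varepsilon\to0$.

Let $(g_\varepsilon,x_\varepsilon,y_\varepsilon)$ be given by Proposition \ref{saddle} for $\theta_\varepsilon$. At $(x_\varepsilon,y_\varepsilon)$ we have $E_{g_\varepsilon}\to c(\theta)$ and $|dE_{g_\varepsilon}|=O(\varepsilon)$. By Lemma \ref{compact}, these triples converge to some $(g,x,y)$ along a sequence $\varepsilon\to0$. The limit $(x,y)$ is a critical point of $E_g$ with positive value and index at most one. By Proposition \ref{index}(b), both $x$ and $y$ project into $\Sigma$, where $\chi>0$. Hence $R_\varepsilon(x_\varepsilon)>0$ and $R_\varepsilon(y_\varepsilon)>0$ for small $\varepsilon$ in the sequence. This contradicts Proposition \ref{index}(a) for $\theta_\varepsilon$.

\medskip
\textbf{Step 2: The torsion is parallel.} We use unitary frames. Since $M$ is spherical, its Cartan tensor vanishes. By \cite{CL}, this means that
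\[
\tfrac16R_{,11}+\tfrac i2RA_{11}-A_{11,0}-\tfrac{2i}3A_{11,\bar11}=0 .
\]
So $A_{11,0}=0$. The commutation relation (see \cite{Lee2})
\[
A_{11,1\bar1}-A_{11,\bar11}=iA_{11,0}+2RA_{11}
\]
then gives $A_{11,1\bar1}=0$. Multiplying by $A_{\bar1\bar1}$ and integrating by parts over $M$, we get $A_{11,1}=0$. Thus $A$ is parallel and nonzero.

\medskip
\textbf{Step 3: Identification of $\tM$.} After multiplying $\theta$ by a constant, we have $|A_{11}|=1$. Since $\tM$ is simply connected, it has a global unitary coframe $\theta^1$ in which $A_{11}=1$. As $A$ is parallel, the connection form vanishes in this coframe. The structure equations become
\[
d\theta=i\theta^1\wedge\theta^{\bar1},\qquad d\theta^1=\theta\wedge\theta^{\bar1}.
\]
The metric $\theta\otimes\theta+|\theta^1|^2$ is lifted from $M$, so it is complete. By Cartan's theorem on coframes with constant structure functions, $\tM$ is the simply connected Lie group with these Maurer-Cartan equations. Therefore the $CR$ manifold $\tM$ is the same for all $M$ with $\lambda(M)=0$ and $\Phi$ not injective. By Lemma \ref{model}, the manifold $M_0$ of Remark \ref{sharp} is one of them. Hence $\tM$ is equivalent to $\tOR$.
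\end{proof}

\section{Classification and the positive $CR$ mass theorem in dimension three}

In this section $n=1$. We write $D_0$, $R_0$, $dV_0$ for the invariant sublaplacian, the (constant, positive) curvature and the volume form of $\theta_0$. We normalize the invariant distance $d$ on the ball $B$ by $1-|p|^2=\cosh^{-2}d(0,p)$. For $p\in B$ and $\xi\in S^3$ put
\[
J_p(\xi)=\frac{1-|p|^2}{|1-\xi\cdot\bar p|^2}.
\]
Then $J_0=1$, and for $\gamma\in PU(2,1)$,
\begin{equation}\label{J}
\gamma^*(J_p\theta_0)=J_{\gamma^{-1}p}\,\theta_0,\qquad\int_{S^3}J_p^2\,dV_0=\vol(S^3).
\end{equation}

Let $\Gamma\subset PU(2,1)$ be discrete. Its limit set $\Lambda(\Gamma)$ is the set of accumulation points of the orbit $\Gamma0$, and $\Gamma$ acts properly discontinuously on $B\cup\Omega(\Gamma)$, where $\Omega(\Gamma)=S^3\setminus\Lambda(\Gamma)$. The critical exponent $\delta(\Gamma)$ is the infimum of the $s>0$ for which $\sum_\gamma e^{-s\,d(0,\gamma0)}$ converges. The group is convex cocompact if $(B\cup\Omega(\Gamma))/\Gamma$ is compact. If $\Lambda(\Gamma)$ has at least two points, an equivalent condition is that $\Gamma$ act cocompactly on the union of the geodesics with both ends in $\Lambda(\Gamma)$; see \cite{Bow}.

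We need two facts from Patterson-Sullivan theory \cite{Co}, valid when $\Lambda(\Gamma)$ has more than two points.
\begin{enumerate}
\item[(F1)] If a nonzero finite measure $\mu$ on $\Lambda(\Gamma)$ satisfies $\mu(\gamma U)=\int_UJ_{\gamma^{-1}0}^{s/2}\,d\mu$ for all $\gamma\in\Gamma$ and all Borel sets $U$, then $\delta(\Gamma)\leq s$.
\item[(F2)] If $\Gamma$ is convex cocompact, the series above diverges at $s=\delta(\Gamma)$, and $\delta(\Gamma)$ is the Hausdorff dimension of $\Lambda(\Gamma)$ for the metric $|1-\xi\cdot\bar\zeta|^{1/2}$.
\end{enumerate}

In the next two lemmas we assume that $\lambda(M)\geq0$, that $\Phi$ is injective, and that $\pi_1(M)$ is infinite. Then $M=\Omega/\Gamma$, where $\Omega=\Phi(\tM)$ and $\Gamma=\Phi_*(\pi_1(M))$. The group $\Gamma$ acts freely and properly discontinuously on $\Omega$, so it is discrete. Choose a contact form on $M$ with $R>0$ or $R\equiv0$, and write its lift to $\Omega$ as $u^2\theta_0$. Let $K\subset\Omega$ be a compact set with nonempty interior such that $\Gamma K=\Omega$.

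\begin{lem}\label{exponent}
The set $\Lambda=S^3\setminus\Omega$ has measure zero and equals $\Lambda(\Gamma)$. If it has more than two points, then $\delta(\Gamma)\leq1$. If $\lambda(M)>0$, then $\sum_\gamma e^{-d(0,\gamma0)}<\infty$.
\end{lem}

\begin{proof}
Suppose that $\gamma_j^{-1}0\to\xi\in\Omega$. Take a neighborhood $U$ of $\xi$ whose translates are disjoint. Since $J_{\gamma_j^{-1}0}\to0$ uniformly outside $U$, \eqref{J} gives $\vol(\gamma_jU)\to\vol(S^3)$, which is impossible. So $\Omega\subset\Omega(\Gamma)$, and the orbit $\Gamma0$ stays away from $K$. Consequently
\begin{equation}\label{dist}
C^{-1}e^{-d(0,\gamma0)}\leq J_{\gamma^{-1}0}^{1/2}\leq Ce^{-d(0,\gamma0)}\quad\text{on }K .
\end{equation}
The invariance of $u^2\theta_0$ means that $u=J_{\gamma^{-1}0}^{1/2}\,(u\circ\gamma)$. So \eqref{dist} shows that the sets $\{u\leq k\}$ are compact in $\Omega$.

Choose a smooth, concave, nondecreasing function $f$ with $f(s)=s$ for $s\leq1$, which is constant for $s\geq2$. Put $f_k(s)=kf(s/k)$. The function $u_k=f_k(u)$ extends smoothly to $S^3$, with a constant value $\geq k$ near $\Lambda$, and it increases to $u$ on $\Omega$ as $k\to\infty$. Since $D_0u=Ru^3\geq0$ on $\Omega$,
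\[
D_0u_k=f_k'(u)D_0u+R_0\big(f_k(u)-uf_k'(u)\big)-4f_k''(u)|\nabla_bu|^2\geq0
\]
there. Also $D_0u_k=R_0u_k>0$ near $\Lambda$. The Green's function of $D_0$ is a positive multiple of $|1-\xi\cdot\bar\zeta|^{-1}$, so it has a positive lower bound. Fixing $\xi_0\in\Omega$, we get
\[
R_0\int_{S^3}u_k\,dV_0=\int_{S^3}D_0u_k\,dV_0\leq Cu_k(\xi_0)\leq Cu(\xi_0).
\]
Letting $k\to\infty$, we find that $\Lambda$ has measure zero, that $u\in L^1(S^3)$, and that the distribution $\mu=D_0u$ is a nonzero finite positive measure on $S^3$. The set $\Omega=\Gamma K$ is closed in $\Omega(\Gamma)$, and we now know it is dense. So $\Omega=\Omega(\Gamma)$.

Let $v\in C^\infty(S^3)$ and $\gamma\in\Gamma$, and abbreviate $J=J_{\gamma^{-1}0}$. By a change of variables and \eqref{TL},
\[
\int v\,d\mu=\int uJ^{3/2}\,(D_0v)\circ\gamma\;dV_0=\int u\,D_0\big(J^{1/2}\,v\circ\gamma\big)\,dV_0 .
\]
This says that $\mu(\gamma U)=\int_UJ^{1/2}d\mu$ for Borel sets $U$. If $R\equiv0$, then $\mu$ is supported on $\Lambda$, and (F1) applies. If $R>0$, then $\mu(K)>0$. The sets $\gamma K$ have bounded overlap, so \eqref{dist} gives
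\[
\mu(K)\sum_\gamma e^{-d(0,\gamma0)}\leq C\sum_\gamma\mu(\gamma K)<\infty. \qedhere
\]
\end{proof}

\begin{lem}\label{cc}
If $\Lambda$ has at least two points, then $\Gamma$ is convex cocompact and $\delta(\Gamma)\leq1$. The inequality is strict if $\lambda(M)>0$.
\end{lem}

\begin{proof}
If $\Lambda$ has exactly two points, then $\Gamma$ acts cocompactly on the geodesic joining them, and $\delta(\Gamma)=0$. Assume that it has more, so that $\delta(\Gamma)\le1$ by Lemma \ref{exponent}. Let $\mathcal C$ be the union of the geodesics with both ends in $\Lambda$. It is $\Gamma$-invariant, and its closure in $\bar B$ meets $S^3$ only in $\Lambda$. Hence $J_p\leq Ce^{-2d(0,p)}$ on $K$, uniformly for $p\in\mathcal C$. Since $\Lambda$ has measure zero, \eqref{J} gives, for $p\in\mathcal C$,
\begin{equation}\label{count}
\vol(S^3)\leq\sum_\gamma\int_KJ_{\gamma^{-1}p}^2\,dV_0\leq C\sum_\gamma e^{-4d(p,\gamma0)} .
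\end{equation}
By the triangle inequality and $\delta(\Gamma)<3/2$,
\[
\#\{\gamma:d(p,\gamma0)\leq m\}\leq\#\{\gamma:d(0,\gamma0)\leq2m\}\leq Ce^{3m}.
\]
So the right side of \eqref{count} is at most $Ce^{-d(p,\Gamma0)}$. Thus $d(p,\Gamma0)$ is bounded on $\mathcal C$, and $\Gamma$ is convex cocompact. The last claim follows from Lemma \ref{exponent} and the divergence in (F2).
\end{proof}

\begin{proof}[Proof of Theorem B]
\textbf{Step 1: The three cases.} Suppose that $\lambda(M)\geq0$. If $\Phi$ is not injective, Theorem A gives (iii). So let $M=\Omega/\Gamma$ with $\Omega=\Phi(\tM)$ simply connected. If $\Gamma$ is finite, then $\Omega=S^3$, and (i) holds with $\delta(\Gamma)=0$. If $\Lambda$ is a single point, then $\Gamma$ acts freely on $H^1$ by similarities. A similarity with ratio different from $1$ has a fixed point, so $\Gamma$ preserves $\Theta$, and (ii) holds. Otherwise Lemma \ref{cc} gives (i), with $\delta(\Gamma)<1$ if $\lambda(M)>0$.

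Conversely, $\lambda(M)=0$ in case (ii), and in case (iii) by Lemma \ref{model}. In case (i) with $\delta(\Gamma)<1$, the series $u=\sum_\gamma J_{\gamma0}^{1/2}$ converges smoothly on compact subsets of $\Omega(\Gamma)$. The form $u^2\theta_0$ is $\Gamma$-invariant and $D_0u=R_0\sum_\gamma J_{\gamma0}^{3/2}>0$, so $\lambda(M)>0$. In case (i) with $\delta(\Gamma)=1$, the contact form built from the Patterson-Sullivan measure in \cite{Na} and \cite{Wa} has $R\equiv0$, so $\lambda(M)=0$.

\medskip
\textbf{Step 2: Embeddability in case (i).} By Selberg's lemma, $\Gamma$ has a torsion free normal subgroup $\Gamma'$ of finite index. The quotient $(B\cup\Omega(\Gamma))/\Gamma'$ is a compact complex manifold with strictly pseudoconvex boundary $M'=\Omega(\Gamma)/\Gamma'$. By \cite{Ko}, $\bar\partial_b$ has closed range in $L^2$ on such a boundary, and a closed strictly pseudoconvex $CR$ manifold is embeddable if and only if $\bar\partial_b$ has closed range. Averaging over the finite group $\Gamma/\Gamma'$ shows that the closed range property passes from $M'$ to $M$.

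\medskip
\textbf{Step 3: Topology in case (i).} Suppose first that $\Gamma$ is infinite. Then $\Gamma'$ is a torsion free word hyperbolic group with boundary $\Lambda(\Gamma)$. This set is finite or, by (F2), has Hausdorff dimension at most one. So its topological dimension is at most one. By \cite{BM}, the cohomological dimension of $\Gamma'$ is $\dim\Lambda(\Gamma)+1\leq2$. Hence $\pi_1(M)\cong\Gamma$ does not contain the fundamental group of a closed aspherical $3$-manifold. This is also true if $\Gamma$ is finite. It follows that every prime summand of $M$ is $S^1\times S^2$ or has finite fundamental group.

Let $N$ be a summand with finite fundamental group, and regard $N$ minus an open ball as a subset of $M$. Let $W\subset S^3$ be a component of its preimage in $\Omega(\Gamma)$. It is compact, and its stabilizer $F\cong\pi_1(N)$ permutes the boundary spheres of $W$ simply transitively. By Alexander's theorem, $S^3\setminus W$ is a disjoint union of balls, one for each boundary sphere. Thus $F$ acts freely on $S^3$, and $S^3/F$ is diffeomorphic to $N$ as an oriented manifold. Being finite, $F$ fixes a point of $B$, so it is conjugate in $PU(2,1)$ to a subgroup of $U(2)$. This proves \eqref{sum}.

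Finally, each $S^3/F_j$ has $\lambda>0$. By Step 1, so does the quotient of $H^1\setminus\{0\}$ by a dilation, which is $S^1\times S^2$. By \cite{CC1}, a connected sum of closed spherical $CR$ manifolds with $\lambda>0$ carries a spherical $CR$ structure with $\lambda>0$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary C]
By Theorem B, $M$ is embeddable. So its Paneitz operator is nonnegative, by \cite[Theorem 1.1]{Ta}. According to \cite[Theorems 1.1 and 1.2]{CMY1}, a closed $CR$ $3$-manifold with $\lambda>0$ and nonnegative Paneitz operator is either the standard sphere, or has positive mass at every point and satisfies $\lambda(M)<\lambda(S^3)$. By \cite[Theorem 1.1]{Af}, positivity of the mass at every point implies that the set of positive solutions of $D_\theta u=u^3$ is compact in every $C^k$, with a uniform positive lower bound.

The Yamabe quotient has a minimizer on the standard sphere and whenever $\lambda(M)<\lambda(S^3)$, by \cite{JL}. This inequality is trivial if $\lambda(M)\leq0$, and we have just proved it in all remaining cases.
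\end{proof}

\end{document}
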